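\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\sz}{\mathsf z}
\newcommand{\sw}{\mathsf w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}
\newcommand{\ri}{\mathrm i}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\TV}{TV}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

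\title{Quantitative Strong Characterization for the Airy Line Ensemble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove a finite-volume, quantitative form of the Aggarwal--Huang characterization of the Airy line ensemble. Consider at least $T^3$ non-intersecting Brownian bridges on $[-T,T]$, with arbitrary random endpoints and an arbitrary random lower boundary. Suppose that the top curve is on average within $\delta T^2$ of a parabola, where $\delta\ge T^{-2}$. We show that, near the origin, the law of the bridges is within $\delta|\log\delta|^{O(1)}$ of the parabolic Airy line ensemble plus an independent affine function. The power of $\delta$ is optimal throughout this range, and a factor $|\log\delta|^3$ cannot be avoided. Sending $T$ to infinity gives a new proof of the original characterization.
\end{abstract}

\maketitle
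\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Preface}

The parabolic Airy line ensemble of Pr\"ahofer--Spohn \cite{PS} is expected to describe the level lines of a random surface near the curved edge of a facet. Corwin--Hammond \cite{CH} showed that it has the \emph{Brownian Gibbs property}: given everything else, finitely many of its curves on a bounded interval are Brownian bridges conditioned to avoid each other and their neighbors. Aggarwal--Huang \cite[Theorem 2.9]{AH} proved a converse, which after a Brownian rescaling reads as follows. Let $\cL=(\cL_1,\cL_2,\ldots)$ be an infinite ensemble on $\mathbb R$ with this property. Suppose that for each $\varepsilon>0$ there is a constant $\mathfrak K$ with
\begin{equation}\label{ah}
\PP\big[|\cL_1(t)+t^2/2|\le\varepsilon t^2+\mathfrak K\big]\ge1-\varepsilon,\qquad\text{for all }t\in\mathbb R.
\end{equation}
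Then $\cL$ is the parabolic Airy line ensemble plus an independent affine function.

This theorem has since been used to identify scaling limits, for instance in \cite{ACH,Li}. The ensemble has also been characterized by the law of its top curve \cite{DM} and by the evolution of its Stieltjes transform \cite{HZ}. These are exact statements about limiting objects, and they give no rates. A finite system offers much less. It has finitely many curves on a bounded interval, above a lower boundary about which nothing may be known. Its top curve is parabolic only up to an error, which can be far larger than the fluctuations one wants to identify. The closest results we know for finite systems with general data are those of Huang \cite{Hu}, on the one-time edge statistics of bridges, and Huang--Xu--Xu \cite{HXX}, on Dyson Brownian motion. Neither allows a lower boundary, and both impose regularity conditions on the data or on the limit shape.

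Here we show that the characterization holds in finite volume with an almost linear error. Suppose the top $T^3$ curves can be resampled on $[-T,T]$, and the first one deviates from $-t^2/2$ by $\delta T^2$ on average. Then near the origin the ensemble is within $\delta|\log\delta|^\kappa$ of an affinely shifted Airy line ensemble, for an absolute constant $\kappa$ (Theorem \ref{main}). Nothing is assumed about the positions of the other curves. The natural guess that the error is $O(\delta)$ turns out to be false, and one must have $\kappa\ge3$ (Theorem \ref{optimal}). We do not determine the smallest admissible $\kappa$.

\subsection{Proof Overview}

We take three ideas from \cite{AH}: locating the deep curves by comparison with watermelons, removing the lower boundary, and then describing a single time by a deformed GUE matrix. We do not use their theorem. The argument has four parts.
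\begin{enumerate}
\item \emph{Boundary removal} (Section \ref{s:removal}). On a slightly shorter interval, we place the ensemble between two ensembles without lower boundary that differ only by added deep curves. The Desnanot--Jacobi identity shows that each added curve has an exponentially small effect on the top one.
\item \emph{Regularity} (Section \ref{s:regular}). We compare two computations of the upper tail of the top curve, one by resampling and one from the matrix model. This shows that the matrix has a regular spectral edge with very high probability.
\item \emph{Curvature approximation} (Section \ref{s:curvature}). The deformation is affine in time, so the edge is analytic in time. As a result the parabolic approximation improves on smaller scales.
\item \emph{Airy statistics} (Section \ref{s:airy}). The correlation kernel of the bridges can be recovered from the Laplace transform of their density at complex times. This turns one-time formulas into an estimate for the whole process.
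\end{enumerate}

\subsection{Notation}

The letters $c,C$ denote positive absolute constants that may change from line to line, also in exponents such as $\Lambda^C$. The constant $C_D$ depends only on $D$. We write $\mathbb H$ for the upper half-plane. Brownian motions have variance one, and $G$ is a GUE matrix with $\E|G_{ij}|^2=1$.

\section{Results}

In this section we state our results. A \emph{bridge ensemble} $\sx=(\sx_1,\ldots,\sx_n)$ on $[a,b]$ consists of independent Brownian bridges from $u_1>\cdots>u_n$ to $v_1>\cdots>v_n$, conditioned on $\sx_1>\cdots>\sx_n>f$. The endpoints and the lower boundary $f$ are deterministic, and $f$ is either continuous with $f(a)<u_n$ and $f(b)<v_n$, or equal to $-\infty$. In the last case we call $\sx$ \emph{free}.

Let $\mathcal A$ be the stationary Airy line ensemble, and for $q>0$ set
\[
\cS_j(t)=2^{-1/3}\mathcal A_j(2^{-1/3}t)-t^2/2,\qquad \cS^{[q]}_j(t)=q^{-1/3}\cS_j(q^{2/3}t).
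\]
The ensemble $\cS^{[q]}$ has the Brownian Gibbs property and follows the parabola $-qt^2/2$. The normalization of \cite{AH} is $q=2^{1/2}$.

\begin{definition}
For $D\ge1$, let $\pi_D\sx=(\sx_j(t)\vee(-D))_{j\ge1,|t|\le D}$, where absent curves count as $-\infty$. Set
\[
d_D(\sx,\sx')=\sup_F\big|\E F(\pi_D\sx)-\E F(\pi_D\sx')\big|,
\]
where $F$ ranges over increasing measurable functionals with values in $[0,1]$. Define $\TV_D$ in the same way, without requiring $F$ to be increasing.
\end{definition}

Thus $d_D$ controls all joint distribution functions in the window, uniformly in the number of curves and times involved.

\begin{assumption}\label{a:main}
Let $T\ge2$ and $\delta\in[T^{-2},1/2]$, and let $\cL_1>\cL_2>\cdots$ be finitely or infinitely many random continuous curves on $[-T,T]$. Assume for some $N\ge T^3$ that $(\cL_1,\ldots,\cL_N)$ is a bridge ensemble conditional on some $\sigma$-algebra $\mathcal F_0$, and that
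\begin{equation}\label{hyp}
\frac1{2T}\int_{-T}^T\E\bigg[1\wedge\frac{|\cL_1(t)+t^2/2|}{T^2}\bigg]dt\le\delta.
\end{equation}
\end{assumption}

\begin{thm}\label{main}
There is an absolute constant $\kappa$ such that the following holds under Assumption \ref{a:main}. There exist a $\sigma$-algebra $\cG$ and a $\cG$-measurable affine function $\ell$ such that, for every $D\ge1$,
\begin{equation}\label{bound}
\E\Big[d_D\big(\mathrm{Law}(\cL-\ell\mid\cG),\,\cS\big)\Big]\le C_D\,\delta|\log\delta|^\kappa.
\end{equation}
\end{thm}

Since $\ell$ is $\cG$-measurable, \eqref{bound} also says that $\cL-\ell$ is nearly independent of $\ell$. The next result, shown in Section \ref{s:optimal}, indicates that only the value of $\kappa$ can be improved.

\begin{thm}\label{optimal}
There are constants $D,C,c>0$ such that the following hold for each $\delta\in(0,c)$.
\begin{enumerate}
\item For every $T\ge C\delta^{-1/2}$, some $\cL$ satisfying Assumption \ref{a:main} makes the left side of \eqref{bound} at least $c\delta$, for every choice of $(\cG,\ell)$.
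\item For all sufficiently large $T$, the same is true with $c\delta|\log\delta|^3$ in place of $c\delta$.
\end{enumerate}
\end{thm}

Under \eqref{ah}, the left side of \eqref{hyp} tends to $0$ as $T\to\infty$. So the following corollary contains \cite[Theorem 2.9]{AH}.

\begin{cor}\label{char}
Let $\cL$ be an infinite line ensemble on $\mathbb R$ with the Brownian Gibbs property. If the left side of \eqref{hyp} tends to $0$ along some sequence $T\to\infty$, then $\cL$ has the law of $\cS+\ell$, for a random affine function $\ell$ independent of $\cS$.
\end{cor}

\begin{rem}
For $\cS$ itself the left side of \eqref{hyp} is of order $T^{-2}$. At this end of the range, with $N\approx T^3$, the error is $N^{-2/3}$ up to logarithms, which is the rate known for the largest GUE eigenvalue \cite{JM}. Some lower bound on $N$ is needed, as a single bridge above a parabola has a different limit \cite{FS}.
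\end{rem}

\section{Proof of Characterization}

In this section we deduce Theorem \ref{main} and Corollary \ref{char} from three propositions, which are established in later sections.

\subsection{Comparison With Free Ensembles}

\begin{definition}
A bridge ensemble $\sx$ on $[-2T,2T]$ with at least $T^3$ curves is \emph{$(T,\delta)$-flat} if $\delta\ge T^{-2}$ and
\[
\sup_{|t|\le T}\E|\sx_1(t)+t^2/2|\le\delta^{1/2}T^2,\qquad\int_{-T}^T\E|\sx_1(t)+t^2/2|\,dt\le\delta T^3.
\]
\end{definition}

The first proposition is proven in Section \ref{s:removal}.

\begin{prop}[Boundary removal]\label{removal}
Let $\sx$ be $(T,\delta)$-flat with $\delta$ sufficiently small. Set $\Lambda=|\log\delta|^{11}$ and $S=T/\Lambda$. There exist a $\sigma$-algebra $\cG$, times $a\in[-2S,-S]$ and $b\in[S,2S]$ measurable with respect to it, and an event in $\cG$ of probability at least $1-\delta$, on which the following holds conditional on $\cG$.

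Some number of top curves of $\sx$ form a bridge ensemble $\sz$ on $[a,b]$, and all other curves lie below $-cT^2$ there. Moreover, there are free ensembles $\sy^\pm$ on $[a,b]$, with between $cT^3$ and $T^3$ curves and with endpoints in $[-T^2,T^2]$, having the following properties.
\begin{enumerate}
\item Both $\sz$ and $\sy^+$ stochastically dominate $\sy^-$, and there is a coupling under which $\sz\le\sy^+$ with probability at least $1-e^{-T}$.
\item Let $\fm=\E\sz_1$ and $\fm^\pm=\E\sy^\pm_1$. On $[a,b]$, the function $\fm$ is within $T$ of the unconditional mean of $\sx_1$, and $|\fm^\pm-\fm|\le\delta^{10}T^2+T$.
\item If $\delta\le T^{-1/10}$, then $|\fm^\pm-\fm|\le T^{-4}$ on $[-S/2,S/2]$.
\end{enumerate}
\end{prop}

The other two, proven in Sections \ref{s:curvature} and \ref{s:airy}, concern free ensembles.

\begin{assumption}\label{a:free}
Let $\Lambda$ be sufficiently large, with $\Lambda\le(\log S)^{12}$. Let $\sy$ be a free ensemble on $[a,b]$, where $-a,b\in[S,2S]$. Assume that it has $n\in[S^3,\Lambda^3S^3]$ curves, with endpoints in $[-\Lambda^2S^2,\Lambda^2S^2]$, and that $\fm=\E\sy_1$ satisfies $|\fm(t)+t^2/2|\le\Lambda^{-100}S^2$ on $[a,b]$. Set
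\[
\varepsilon=S^{-2}+S^{-3}\int_{-S/2}^{S/2}|\fm(t)+t^2/2|\,dt.
\]
\end{assumption}

\begin{prop}[Curvature approximation]\label{curvature}
Adopt Assumption \ref{a:free}. There is a quadratic polynomial $P$ with $|P''+1|\le\Lambda^C(\varepsilon+S^{-3/2}+e^{-\Lambda})$, such that $|\fm(t)-P(t)|\le\Lambda^C(|t|^3/S+S^{1/2})$ for $|t|\le S\Lambda^{-C}$.
\end{prop}

\begin{prop}[Airy statistics]\label{airy}
Adopt Assumption \ref{a:free}, and suppose that $\Lambda\ge(\log S)^2$. There is an affine function $\ell$, with $|\ell(0)|\le S^2$ and $|\ell'|\le S$, such that $\TV_D(\sy-\ell,\cS)\le C_D\Lambda^C\varepsilon$ for all $D$. Moreover, for any $q>0$ and any affine function $\ell_0$,
\begin{equation}\label{lip}
\TV_D(\cS^{[q]}+\ell_0,\cS)\le C_D\big(|q-1|+|\ell_0(0)|+|\ell_0'|\big).
\end{equation}
\end{prop}

We may give $P$ and $\ell$ rational coefficients, so they can be chosen measurably in the endpoints.

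\subsection{Proofs of Theorem \ref{main} and Corollary \ref{char}}

We use two facts recalled in Section \ref{s:facts}. The mean of the top curve of a bridge ensemble is concave, and the curve has Gaussian tails about its mean on the scale $(b-a)^{1/2}$.

\begin{proof}[Proof of Theorem \ref{main}]
The function $x\log^\kappa(e^{\kappa+1}/x)$ is concave and increasing on $(0,2]$. So by Jensen's inequality we may condition on $\mathcal F_0$ and treat a single bridge ensemble. We may also assume that $\delta$ is small. By \eqref{hyp} and concentration, every subinterval of length $C\delta^{1/2}T$ contains a time at which $|\E\cL_1(t)+t^2/2|\le C\delta^{1/2}T^2$. Concavity extends this bound to $[-T/2,T/2]$, where the truncation in \eqref{hyp} then has a negligible effect. Hence the ensemble is $(T/2,C\delta)$-flat, and it suffices to prove \eqref{bound} for a $(T,\delta)$-flat ensemble $\sx$.

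Apply Proposition \ref{removal} and restrict to its event. Both $\sy^\pm$ satisfy Assumption \ref{a:free}; denote their values of $\varepsilon$ by $\varepsilon^\pm$.

Suppose first that $\delta\le T^{-1/10}$. Then $\Lambda\ge(\log S)^2$, and Proposition \ref{airy} gives affine functions $\ell^\pm$. Set $\eta=\Lambda^C(\varepsilon^++\varepsilon^-)$. By part (3) of Proposition \ref{removal} and Jensen's inequality, $\E\eta\le\Lambda^C\delta$. We may assume below that $\eta$ is small and that $D\le S$, since otherwise the bound we seek is trivial.

Fix $t\in\{0,1\}$. In a monotone coupling, $0\le\sy_1^+(t)-\sy_1^-(t)\le T^{-2}$ with probability at least $1-2T^{-2}$. The distribution functions of $\sy^\pm_1(t)-\ell^\pm(t)$ are within $C\eta$ of that of $\cS_1(t)$ on $[-10,\infty)$, and $\cS_1(t)$ has a positive continuous density. Comparing medians gives $|\ell^+(t)-\ell^-(t)|\le C\eta$. By \eqref{lip}, both $\sy^+-\ell^-$ and $\sy^--\ell^-$ are therefore within $C_D\eta$ of $\cS$ in $\TV_D$. The curves of $\sx$ outside $\sz$ lie below $\ell^--D$ on $[-D,D]$. So part (1) of Proposition \ref{removal} shows that the conditional law of $\sx-\ell^-$ is within $C_D\eta$ of $\cS$ in $d_D$. This proves \eqref{bound} in the first case.

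Suppose next that $\delta>T^{-1/10}$. Then $\varepsilon^-\le\Lambda^4\delta$. Let $P$ be given by Proposition \ref{curvature} for $\sy^-$, and set $q=-P''=1+O(\Lambda^C\delta)$ and $T'=\delta^3T$. Define
\[
\sx'(t)=q^{1/3}\big(\sz(q^{-2/3}t)-P(0)-P'(0)q^{-2/3}t\big),\qquad|t|\le2T',
\]
and condition also on $\sx'(\pm2T')$. By concentration, outside an event of probability $\delta$, the conditional expectation of $|\sx'_1(t)+t^2/2|$ is for all $t$ at most
\[
\Lambda^CT'^3/S+C\delta^{10}T^2+CT\le\delta^2T'^2/2.
\]
Thus $\sx'$ is $(T',\delta^2)$-flat.

We repeat this step, obtaining parameters $\delta_k=\delta^{2^k}$. The scale $T$ only decreases, so the first case applies after finitely many steps. The exceptional events have total probability $O(\delta)$, and the product of the curvatures $q$ is $Q=1+O(\delta|\log\delta|^C)$. Let $\cG$ be generated by all of the conditionings. Undoing the rescalings gives \eqref{bound} with $\cS^{[Q]}$ in place of $\cS$, and \eqref{lip} concludes the proof.
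\end{proof}

\begin{proof}[Proof of Corollary \ref{char}]
Theorem \ref{main} gives affine functions $\ell_k$ such that $\cL-\ell_k$ converges to $\cS$ in finite-dimensional distributions and is asymptotically independent of $\ell_k$. Evaluating the top curve at times $0$ and $1$ shows that $(\ell_k)$ is tight. Along a subsequence, $(\cL-\ell_k,\ell_k)$ therefore converges to an independent pair $(\cS,\ell)$, whose sum has the law of $\cL$.
\end{proof}

\section{Miscellaneous Preliminaries}

In this section we collect standard facts about bridge ensembles, and three short lemmas.

\subsection{Monotonicity, Concavity, and Concentration}\label{s:facts}

Bridge ensembles are preserved by affine shifts and Brownian scaling. They satisfy the Gibbs property, also on stopping domains, and they are stochastically increasing in their endpoints and boundaries \cite[Lemmas 2.5--2.7]{CH}. Their time discretizations have log-supermodular densities, so they satisfy the FKG inequality.

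For each $k$, the function $\E\sum_{i\le k}\sx_i(t)$ is concave. Indeed, removing the lower boundary of the top $k$ curves on a subinterval lowers them and makes their sum a Brownian bridge.

A bridge ensemble is a Gaussian measure conditioned on a convex set. Its marginals are therefore log-concave, and any functional $F$ that is $\sigma$-Lipschitz for the Cameron--Martin norm satisfies
\begin{equation}\label{conc}
\E e^{\theta(F-\E F)}\le e^{\theta^2\sigma^2/2},\qquad\theta\in\mathbb R.
\end{equation}
See \cite{Le}; convexity was applied to line ensembles in this way by Wu \cite{Wu}. By Jensen's inequality, conditional expectations of $F$ also satisfy \eqref{conc}. An increment $\sx_k(t)-\sx_k(t')$ has $\sigma^2\le|t-t'|$. So by chaining, $\sup_t|\sx_k(t)-\E\sx_k(t)|$ has Gaussian tails on the scale $(b-a)^{1/2}$.

A \emph{watermelon} is the limit of a free ensemble in which the starting points merge, and so do the ending points. It is the spectrum of a Hermitian Brownian bridge. Set
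\[
\tau(t)=\frac{(t-a)(b-t)}{b-a}.
\]
A watermelon with $k$ curves stays within $C(k(b-a))^{1/2}$ of its chord, both in expectation and with probability $1-e^{-k}$. For large $k$, its profile at time $t$ is a semicircle of radius $2(k\tau(t))^{1/2}$ about the chord, and its top curve follows the edge of this semicircle.

\subsection{Path Locations and the Upper Tail}

The first lemma is a local version of the location bounds in \cite[Section 6]{AH}, and it uses the same three comparisons.

\begin{lem}\label{location}
Let $\sx$ be a bridge ensemble with at least $T^3$ curves, on an interval of length at most $4T$ that contains $[-T,T]$. Suppose $|\E\sx_1(t)+t^2/2|\le B$ on $[-T,T]$, where $B\ge T^{1/2}$. Then, for $|t|\le T/2$ and $CB^{3/2}\le k\le cT^3$,
\[
ck^{2/3}\le-t^2/2-\E\sx_k(t)\le Ck^{2/3}.
\]
\end{lem}

\begin{proof}
Let $r=C_1k^{1/3}$, with $C_1$ large. We claim that each interval $[t_0-r,t_0+r]\subseteq[-T,T]$ contains a time at which $\E\sx_k(t)\ge-t^2/2-2r^2$. After an affine shift and a translation, take $t_0=0$. If the claim fails, then with probability $0.99$ we have $\sx_1(\pm r)\le h:=-r^2/2+CB$, and $\sx_k\le h-r^2$ on $[-r,r]$. A watermelon with $k-1$ curves at level $h$ stays within $C(kr)^{1/2}\le r^2/4$ of $h$ with probability $0.99$. By monotonicity, $\sx_1(0)\le-r^2/4+CB$ with probability $0.9$. This contradicts concentration about $\E\sx_1(0)\ge-B$.

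Between two such times, compare the top $k$ curves with the watermelon that joins the values of $\sx_k$. This gives the upper bound for $|t|\le3T/4$. The same comparison on $[t,t+k^{1/3}]$ gives, for $\theta\in(0,1/2)$,
\[
\E\sx_1(t+\theta k^{1/3})\ge(1-\theta)\E\sx_k(t)+\theta\,\E\sx_k(t+k^{1/3})+c\theta^{1/2}k^{2/3}.
\]
Hence $(1-\theta)(\E\sx_k(t)+t^2/2)\le B+(C\theta-c\theta^{1/2})k^{2/3}$. Taking $\theta$ small gives the lower bound.
\end{proof}

The next lemma is an instance of the tangent method, which was developed for Brownian line ensembles by Ganguly--Hegde \cite{GH}.

\begin{lem}\label{tangent}
Adopt Assumption \ref{a:free}. For $|t_0|\le S/2$ and $\lambda\in[0,S]$,
\[
\Big|\log\E e^{\lambda(\sy_1(t_0)+t_0^2/2)}-\lambda^3/24\Big|\le2\lambda\Lambda^{-100}S^2.
\]
\end{lem}

\begin{proof}
After an affine shift and a translation, take $t_0=0$. Set $B=\Lambda^{-100}S^2$, and let $\E_\lambda$ denote the law tilted by $e^{\lambda\sy_1(0)}$. Under it, given the other curves, $\sy_1(t)+\lambda|t|/2$ is a Brownian bridge conditioned to stay above $\sy_2(t)+\lambda|t|/2$. Its mean is concave, and FKG gives $\E_\lambda\sy_1(\pm\lambda/2)\ge-\lambda^2/8-B$. Thus $\E_\lambda\sy_1(0)\ge\lambda^2/8-B$.

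By monotonicity, the tilted $\sy_2$ is dominated by the untilted $\sy_1$. So the maximum of $\sy_2(t)+\lambda|t|/2$ has tilted mean at most $\lambda^2/8+B+CS^{1/2}$, with the endpoints of the bridge obeying the same bound. Raising the endpoints and the boundary to a common constant level gives $\E_\lambda\sy_1(0)\le\lambda^2/8+2B$. Now integrate in $\lambda$.
\end{proof}

\subsection{Analytic Continuation}

\begin{lem}\label{poly}
Let $I\subset\mathbb C$ be a segment of length $r$. Let $F$ be analytic and bounded by $M$ within distance $10r$ of $I$, and let $\mu$ be the average of $|F|$ over $I$. Then for any integer $k\ge1$, we have $|F|\le Ck^2(\mu+Me^{-k})$ within distance $r/k^2$ of $I$.
\end{lem}

\begin{proof}
The degree $k$ Taylor polynomial $p$ at the midpoint of $I$ is within $CMe^{-k}$ of $F$ in this region. Markov's inequality for polynomials bounds $\sup_I|p|$ by $Ck^2$ times the average of $|p|$. The Bernstein--Walsh inequality gives $|p|\le C\sup_I|p|$ within distance $r/k^2$ of $I$.
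\end{proof}

\section{Boundary Removal}\label{s:removal}

In this section we establish Proposition \ref{removal}.

\subsection{The Effect of One Deep Curve}

\begin{lem}\label{jacobi}
Fix $u_0>\cdots>u_{l+1}$ and $v_0>\cdots>v_{l+1}$, and an interval of length $L$. Let $p_k$ be the probability that a Brownian bridge from $u_0$ to $v_0$ stays above an independent free ensemble from $(u_1,\ldots,u_k)$ to $(v_1,\ldots,v_k)$. Suppose that in each sequence at most a third of the $l+1$ gaps are smaller than $\varsigma$. Then
\[
p_{l+1}/p_l\ge1-\exp\big(-(l+1)\varsigma^2/3L\big).
\]
\end{lem}

\begin{proof}
Let $Z(u,v)=\det[e^{-(u_i-v_k)^2/2L}]$. Set $u^0=(u_1,\ldots,u_{l+1})$ and $u^1=(u_0,\ldots,u_l)$, let $u^\theta$ interpolate linearly between them, and do the same for $v$. The Karlin--McGregor formula and the Desnanot--Jacobi identity give
\[
1-\frac{p_{l+1}}{p_l}=\frac{Z(u^1,v^0)Z(u^0,v^1)}{Z(u^1,v^1)Z(u^0,v^0)}
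=\exp\bigg(-\int_0^1\!\!\int_0^1\sum_{i,k}(u_i^1-u_i^0)(v_k^1-v_k^0)H_{ik}(u^\theta,v^{\theta'})\,d\theta\,d\theta'\bigg),
\]
where $H_{ik}=\partial_{u_i}\partial_{v_k}\log Z$. By the same identity, $Z^2H_{ik}$ is a product of two determinants. One omits $u_i$ and $v_k$, and the other is a confluent one in which both are doubled. The heat kernel is totally positive, so $H_{ik}\ge0$.

Translating $v$ gives $\sum_k\partial_{v_k}\log Z=L^{-1}\sum_k(u_k-v_k)$, and similarly for $u$. Thus $LH$ is doubly stochastic. It therefore gives mass at least $(l+1)/3$ to the pairs $(i,k)$ for which both gaps are at least $\varsigma$.
\end{proof}

\subsection{Times With Few Small Gaps}

Adopt the notation of Proposition \ref{removal}. By Lemma \ref{location}, we may fix $c_1\in(0,1/10)$ and indices $j<n\le T^3$, both of order $T^3$, such that $\E\sx_j\ge-c_1T^2$ and $\E\sx_n\le-4c_1T^2$ on $[-4S,4S]$, and $\E\sx_n\ge-CT^2$ on $[-T/2,T/2]$. Set
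\[
s=T^{-2}\Lambda^{-2/3},\qquad\varsigma=c_0s^{1/2},\qquad g_k=\sx_k-\sx_{k+1},\qquad\Phi(t)=\sum_{k<n}1\wedge\big(2-g_k(t)/\varsigma\big)_+.
\]
Then $\Phi(t)$ bounds the number of gaps smaller than $\varsigma$. The integration by parts used below is similar to one that Dauvergne--Syed \cite{DS} applied to the KPZ line ensemble.

\begin{lem}\label{gaps}
If the constant $c_0$ is small enough then, with probability at least $1-e^{-c\Lambda^{1/3}}$, both $[-2S,-S]$ and $[S,2S]$ contain a time at which $\Phi\le j/4$.
\end{lem}

\begin{proof}
Let $\E'$ and $\PP'$ be conditional on the curves outside $(-4S,4S)$. Set
\[
\xi_i(t)=\sx_i(t)-\tfrac12\big(\sx_i(t-s)+\sx_i(t+s)\big),\qquad\mathfrak b_k(t)=\E'\sum_{i\le k}\xi_i(t)\ge0,\qquad\Theta=\sum_{k\le n}\sum_{i\le k}\sx_i.
\]
The function $\E\Theta$ is concave and $O(T^8)$ on $[-T/2,T/2]$, so it is $CT^7$-Lipschitz on $[-4S,4S]$. By \eqref{conc}, outside probability $e^{-T}$, the concave function $\E'\Theta$ exceeds its chord over $[-4S,4S]$ by at most $CT^7S$. Its derivative then varies by at most $CT^7$ on $[-3S,3S]$. Hence the average of $\mathfrak b_k(t)$ over $k\le n$ and $|t|\le2S$ is at most $Cs^2T^4/S=Cs^{1/2}$.

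Fix $t$, and condition on the paths with the tent functions of heights $\xi_1,\ldots,\xi_n$ on $[t-s,t+s]$ subtracted. Then $(\xi_i)$ consists of independent centered Gaussians of variance $s/2$, restricted to a polyhedron of the form $\{\xi_k-\xi_{k+1}>r_k\}_{k\le n}$, where we read $\xi_{n+1}=0$. Integration by parts gives positive measures $\sigma_k$ on the faces, with $\sigma_0=0$, such that
\[
\E'[\partial_kF]=2s^{-1}\E'[\xi_kF]-\sigma_k(F)+\sigma_{k-1}(F).
\]
Taking $F=1$ shows that $\sigma_k$ has mass $2\mathfrak b_k/s$. Now take $F=g_k\wedge2\varsigma$, and note that $\E'|\xi_k|\le s^{1/2}+\mathfrak b_k+\mathfrak b_{k-1}$ by \eqref{conc}. This gives
\[
\PP'[g_k(t)<2\varsigma]\le C\varsigma s^{-1}\big(s^{1/2}+\mathfrak b_k(t)+\mathfrak b_{k-1}(t)\big).
\]
So the average of $\Phi/n$ over either interval has conditional mean at most $Cc_0\le j/8n$. This average is a Lipschitz functional with $\sigma^2\le CS/(n\varsigma^2)\le C\Lambda^{-1/3}$, and the lemma follows from \eqref{conc}.
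\end{proof}

\subsection{Proof of Proposition \ref{removal}}

\begin{proof}[Proof of Proposition \ref{removal}]
Let $a$ be the first time in $[-2S,-S]$, and $b$ the last time in $[S,2S]$, at which $\Phi\le j/4$. If there is none, take $-S$ or $S$, respectively. These form a stopping domain. Let $\cG$ be generated by everything except the top $n-1$ curves on $(a,b)$. Given $\cG$, these curves form a bridge ensemble $\sz$; denote its endpoints by $u$ and $v$.

By Lemma \ref{gaps} and concentration, the following hold with probability $1-\delta$. We have $\Phi\le j/4$ at $a$ and $b$; the first $j$ entries of $u$ and $v$ lie in $[-2c_1T^2,T^2]$; and on $[a,b]$ we have $\sx_n\le-3c_1T^2$ and $|\fm-\E\sx_1|\le T$.

Let $\sy^-$ be the free ensemble with the first $j$ endpoints. Let $\sy^+$ have these together with
\[
u_k^+=u_k\vee\big(u_j-(k-j)\varsigma\big),\qquad v_k^+=v_k\vee\big(v_j-(k-j)\varsigma\big),\qquad j<k<n.
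\]
Both $n\varsigma$ and $(nS)^{1/2}$ are much smaller than $T^2$. So, by comparison with a watermelon, $\sy^+$ stays above $-3c_1T^2$ with probability $1-e^{-T}$. Monotonicity now gives part (1), as well as $\fm^-\le\fm\le\fm^++T^{-5}$. It remains to bound $\fm^+-\fm^-$.

Fix $t_0\in(a,b)$. Subtract a supporting line of the concave function $\fm^-$, so that $\fm^-\le0=\fm^-(t_0)$. Set $h=\log T$. Let $\mathsf B$ be an independent Brownian bridge with both endpoints at $10hS^{1/2}$, and let $p^\pm=\PP[\mathsf B>\sy_1^\pm]$. At most $j/4$ gaps of $u^+$ are smaller than $\varsigma$, and the same holds for $v^+$. Also $j\varsigma^2/S\ge c\Lambda^{1/3}$. Adding one curve at a time, Lemma \ref{jacobi} gives
\begin{equation}\label{pp}
p^+\ge e^{-\Xi}p^-,\qquad\Xi=2T^3e^{-c\Lambda^{1/3}}.
\end{equation}
By \eqref{conc} and chaining on dyadic scales, with probability $1-e^{-ch^2}$ we have
\begin{equation}\label{modulus}
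|\sy_1^-(t_0)|\le hS^{1/2},\qquad\sy_1^-(t)\le\sy_1^-(t_0)+\psi(t)\ \text{ for all }t,\qquad\text{where }\psi(t)=h\big(|t-t_0|+T^{-30}\big)^{1/2}.
\end{equation}
In particular $p^-\ge1/2$. On the other hand,
\[
p^+\le\PP[\sy_1^+(t_0)<\mathsf B(t_0)]\le\exp\big(-c(\fm^+(t_0)-10hS^{1/2})_+^2/S\big).
\]
Thus $\fm^+(t_0)\le CS^{1/2}(h+\Xi^{1/2})$, which gives part (2).

For part (3), let $|t_0|\le S/2$ and $\theta=T^{-10}$, and couple $\sy^-\le\sy^+$. Let $\mathcal E$ be the event that \eqref{modulus} holds and $\sy_1^+(t_0)\ge\sy_1^-(t_0)+3\theta$. Condition on the two ensembles and restrict to $\mathcal E$. The event $\mathsf B(t_0)-\sy^-_1(t_0)\in[\theta,2\theta]$ has probability at least $e^{-Ch^2}$, and on it $\mathsf B$ fails to stay above $\sy_1^+$.

Given such a value of $\mathsf B(t_0)$, on each side of $t_0$ the path $\mathsf B$ is a centered bridge plus a linear function. This linear function rises away from $t_0$ faster than the chord of $2\psi$. The centered bridge is bounded in absolute value by $\psi$ with probability at least $1/2$, and this event is symmetric. Shift it by $2\psi$ minus its chord, a function whose squared Cameron--Martin norm is at most $Ch^3$. Since $2\psi(t_0)<\theta$, the shifted event forces $\mathsf B>\sy_1^-$. Hence
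\[
e^{-Ch^3}\PP[\mathcal E]\le p^--p^+\le\Xi,
\]
by \eqref{pp}. If $\delta\le T^{-1/10}$, then $\Lambda\ge h^{10}$, so $\PP[\mathcal E]\le T^{-100}$. The Cauchy--Schwarz inequality now gives $\fm^+(t_0)\le T^{-5}$.
\end{proof}

\section{Regularity of the Edge}\label{s:regular}

In this section and the next two we adopt Assumption \ref{a:free}, and set $R=S\Lambda^{-4}$.

\subsection{The Matrix Model}

Let $U$ and $V$ be the diagonal matrices of starting and ending points. Let $W$ be a random unitary matrix with density proportional to $\exp(\Tr UWVW^*/(b-a))$ relative to Haar measure, and set
\[
A(t)=\frac{b-t}{b-a}U+\frac{t-a}{b-a}WVW^*.
\]
For each fixed $t\in(a,b)$, the vector $\sy(t)$ has the law of the spectrum of $A(t)+\tau(t)^{1/2}G$, with $G$ independent of $W$; see \cite{Gu} and \cite[Section 4.7]{AH}. When discussing one time we identify the two. Observe that the law of $W$ does not depend on $t$, and that $\|A(0)\|\le\Lambda^2S^2$ and $\|A'\|\le\Lambda^2S$.

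Define
\[
\cX_t(\omega)=\omega+\tau(t)\Tr\big(\omega-A(t)\big)^{-1}.
\]
By \cite{Bi}, each $z\in\mathbb H$ has a unique preimage $\omega_t(z)\in\mathbb H$ under $\cX_t$. Moreover, $g_t(z)=(z-\omega_t(z))/\tau(t)$ is the Cauchy transform of a measure of mass $n$, so $\Im\omega_t(z)\ge\Im z$.

We also use the formula of Br\'ezin--Hikami \cite{BH},
\begin{equation}\label{bh}
\E\Tr e^{Z+\sigma G}=\frac{e^{\sigma^2/2}}{2\pi\ri\sigma^2}\oint e^\omega\frac{\det(\omega+\sigma^2-Z)}{\det(\omega-Z)}\,d\omega,
\end{equation}
where the contour encloses the spectrum of $Z$. By analyticity it holds for all complex $Z$ and $\sigma$. Hence, for complex $t$ and $\lambda$ and any base point $\omega_0$,
\begin{equation}\label{mw}
M_W(t,\lambda):=\E\big[\Tr e^{\lambda(A(t)+\tau(t)^{1/2}G)}\,\big|\,W\big]=\frac1{2\pi\ri\lambda}\oint\exp\bigg(\int_z^{z+\lambda}\cX_t\big(\omega_0+\tau(t)\zeta\big)d\zeta\bigg)dz.
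\end{equation}

The next estimate is standard, and we prove it by the method of characteristics, as in \cite{HL}.

\begin{lem}\label{free}
If $|t|\le S/2$ and $\Im z\ge S^2\Lambda^{-20}$, then $\E[\sum_i(z-\sy_i(t))^{-1}\mid W]=g_t(z)+O(\Lambda^CS^{-5})$.
\end{lem}

\begin{proof}
Fix $W$. Let $F_s(z)=\Tr(z-A(t)-s^{1/2}G)^{-1}$ and $f_s=\E F_s$. Gaussian integration by parts gives $\partial_sf_s+f_sf_s'=-\mathrm{Cov}(F_s,F_s')$. By the Poincar\'e inequality, this is $O(nS(\Im z)^{-5})=O(\Lambda^CS^{-6})$.

Solve $\partial_sz_s=f_s(z_s)$ backward from $z_\tau=z$, noting that $\Im z_s\ge\Im z$. Along this path $f_s(z_s)=f_0(z_0)+O(\Lambda^CS^{-5})$, so $\cX_t(z_0)=z+O(\Lambda^CS^{-4})$. Finally, $g_t(\cX_t(z_0))=f_0(z_0)$, and $|g_t'|\le\Lambda^C/S$ near $z$.
\end{proof}

\subsection{Likelihood of a Regular Edge}

\begin{prop}\label{regular}
There is a deterministic $\omega_*\in\mathbb R$ such that, with probability at least $1-e^{-R^3}$,
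\begin{equation}\label{reg}
A(0)\le\omega_*-100\tau(0)R,\qquad\big|\cX_0(\omega_*+\tau(0)\zeta)-\zeta^2/2\big|\le R^2/100\quad\text{for }|\zeta|\le50R.
\end{equation}
\end{prop}

We call $W$ \emph{regular} if \eqref{reg} holds.

\begin{proof}
It suffices to take any sequence of ensembles with $\Lambda\to\infty$ and to prove the claim along a subsequence.

\emph{Step 1: The limiting profile.} The functions $R^{-5}\E\sum_{i\le kR^3}\sy_i(tR)$, interpolated linearly in $k$, are concave in each of $t$ and $k$. They are locally bounded by Lemma \ref{location}, so they converge locally uniformly along a subsequence.

Fix $t\in\mathbb R$. Write $y_i=\sy_i(tR)+t^2R^2/2$, $A=A(tR)+t^2R^2/2$ and $\tau=\tau(tR)$, and define $\cX$ and $\omega(z)$ from this matrix. The measures $R^{-3}\sum_i\delta_{\E y_i/R^2}$ converge vaguely to a measure $\mu_t$ on $(-\infty,0]$. It is continuous in $t$ and satisfies $cx^{3/2}\le\mu_t[-x,0]\le Cx^{3/2}$. Set
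\[
\sw_t(z)=\int\Big(\frac1{|x|}-\frac1{z-x}\Big)\mu_t(dx),\qquad\bar g(z)=\sum_i\frac1{z-\E y_i},\qquad\omega_*=R^2-\tau\bar g(R^2)-\tau R\,\sw_t(1).
\]
Then $cx^{1/2}\le\sw_t(x)\le Cx^{1/2}$ for $x>0$. By Lemma \ref{location}, $R\sum_{i>kR^3}(\E y_i)^{-2}\le C(k^{-1/3}+\Lambda^{-1})$. Since also $R/\tau\to0$, we obtain
\begin{equation}\label{wconv}
\big(R^2z-\tau\bar g(R^2z)-\omega_*\big)/\tau R\longrightarrow\sw_t(z),\qquad z\notin(-\infty,0].
\end{equation}

Call $A$ \emph{typical} if $\|y-\E y\|_2\le CR^2S^{1/2}$ has conditional probability at least $1/2$. By \eqref{conc}, this fails with probability at most $e^{-R^4}$. For typical $A$, Lemma \ref{free} and concentration in $G$ show that $\bar g$ may be replaced by $g$ in \eqref{wconv} when $z\in\mathbb H$. That is, $(\omega(R^2z)-\omega_*)/\tau R\to\sw_t(z)$ locally uniformly on $\mathbb H$.

\emph{Step 2: Outliers.} Write the eigenvalues of $A$ as $\omega_*-\tau R\beta_i$, with $\beta_1\le\beta_2\le\cdots$. We claim that for each fixed $x>0$, eventually
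\begin{equation}\label{outlier}
\PP\big[\beta_1\le1.3\sqrt{2x}-\sw_t(x)\big]\le\exp(-x^{3/2}R^3/25).
\end{equation}
Take $A$ typical and diagonal, with its largest entry $A_{11}$ first. Let $y_i'$ be the eigenvalues of $A+\tau^{1/2}G$ with the first row and column deleted. By the Schur complement formula, $y_1\ge xR^2$ holds if $y_1'\ge xR^2$, and otherwise it holds if
\[
\tau^{-1/2}G_{11}+\sum_i\frac{\chi_i}{xR^2-y_i'}\ge\frac{xR^2-A_{11}}\tau.
\]
Here the $\chi_i$ are standard exponential variables, independent of each other, of $G_{11}$, and of $y'$. By \eqref{wconv}, the right side equals $\bar g(xR^2)+R(\sw_t(x)+\beta_1+o(1))$.

Consider the weights $(xR^2-y_i'\wedge\E y_{i+1})^{-1}$ for $i\ge2$, which are at most $O(R^{-2})$. Since $y_i'\ge y_{i+1}$, with conditional probability $1/2$ these weights sum to at least $\bar g(xR^2)-o(R)$, and $y_1'\ge-o(R^2)$. By Chebyshev's inequality, the terms on the left other than $i=1$ then likely contribute at least $\bar g(xR^2)-o(R)$. On the event in \eqref{outlier}, it therefore suffices that $\chi_1\ge(1.3x\sqrt{2x}+o(1))R^3$. So there
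\[
\PP[y_1\ge xR^2\mid A]\ge\exp\big(-(1.3x\sqrt{2x}+o(1))R^3\big).
\]
Lemma \ref{tangent} at $\lambda=R\sqrt{8x}$ gives $\PP[y_1\ge xR^2]\le\exp(-(\frac43x\sqrt{2x}-o(1))R^3)$. Dividing the two bounds proves \eqref{outlier}.

\emph{Step 3: The inverse of $\sw_t$.} Set $\varphi_A(\zeta)=R^{-2}\cX(\omega_*+\tau R\zeta)$, so that $\varphi_A''=2R^{-3}\sum_i(\zeta+\beta_i)^{-3}$. Consider any sequence of typical $A$ with $\beta_1\ge\beta_*-o(1)$, where $\beta_*\ge0$. Such sequences exist for $\beta_*=0$, by \eqref{outlier} with $x\to0$.

By Step 1, $\varphi_A$ converges to $\sw_t^{-1}$ on a small disc, which we choose inside $\{0<\arg\zeta<\pi/20\}$. The terms of $\varphi_A''$ cannot cancel there, so $R^{-3}\sum_i(1+\beta_i)^{-3}$ is bounded. By Vitali's theorem, $\varphi_A$ converges on $\mathbb C\setminus(-\infty,-\beta_*]$ to a function $\varphi$ that inverts $\sw_t$. It satisfies
\[
\varphi''(\zeta)=2\alpha_\infty+2\int(\zeta+\beta)^{-3}\nu(d\beta),
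\]
for a constant $\alpha_\infty\ge0$ and a measure $\nu$ on $[\beta_*,\infty)$. Since $c\zeta^2\le\varphi(\zeta)\le C\zeta^2$ on $(0,\infty)$, we have $\varphi(0^+)=\varphi'(0^+)=0$, $\varphi''(0^+)<\infty$, and $\alpha_\infty>0$.

Set $q_t=1/\varphi''(0^+)$. Then $\sw_t(x)\sim\sqrt{2q_tx}$ as $x\to0$. Karamata's Tauberian theorem for Stieltjes transforms \cite[Section 1.7]{BGT} gives
\begin{equation}\label{karamata}
\mu_t[-x,0]\sim\frac{2\sqrt{2q_t}}{3\pi}x^{3/2},\qquad x\to0.
\end{equation}

\emph{Step 4: The times with $q_t<3/2$ are dense.} Suppose that some interval contains no such time. By \eqref{karamata}, there is an $x_0>0$ such that uncountably many $t$ in it satisfy $\mu_t[-x,0]\ge\frac{2\sqrt{2.8}}{3\pi}x^{3/2}$ for all $x\le x_0$. So there are two such times $t_0\pm s$, with $s$ arbitrarily small.

Consider the limit shape of a watermelon of mass $k$ on $[t_0-r,t_0+r]$. Choose $(2k/r^3)^{1/2}=1.2$, and $k$ so small that the width of the shape is less than $x_0$. Its upper edge is an ellipse with second derivative $-1.2$ at $t_0$. For small $s$, its density at times $t_0\pm s$ and depth $x$ is at most $\sqrt{2.6x}/\pi$. Shift it affinely so that its edge meets the parabola $-t^2/2$ at these two times. There it lies below the top $kR^3$ curves of $\sy$, up to $o(R^2)$. By monotonicity it also does so at $t_0$. But its edge exceeds the parabola at $t_0$ by at least $0.1s^2$, a contradiction.

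\emph{Step 5: If $q_t<3/2$, then $\sw_t(z)=\sqrt{2z}$.} Since $\sqrt{3/2}<1.3$, the bound \eqref{outlier} with $x$ small gives $\beta_*,c_*>0$ such that, outside probability $e^{-c_*R^3}$, the matrix $A$ is typical with $\beta_1\ge\beta_*$. In particular $\varphi$ is analytic at $0$.

Fix a small $\lambda>0$. For such $A$, let $z_*$ be the real minimizer of $\int_z^{z+\lambda}\varphi_A$ near $0$. At $z=z_*+\zeta$, this integral exceeds its minimum by
\[
R^{-3}\int_0^\lambda\sum_i\frac{\zeta^2\,d\theta}{(\beta_i+z_*+\theta)^2(\beta_i+z_*+\theta+\zeta)}.
\]
On the rays $\arg\zeta=\pm5\pi/8$, the real part of this expression is at most a negative constant times $|\zeta|^2\wedge|\zeta|$. Laplace's method in \eqref{mw} thus gives, uniformly in such $A$,
\[
R^{-3}\log\E\Big[\sum_ie^{\lambda Ry_i}\,\Big|\,A\Big]\longrightarrow f(\lambda):=\min_z\int_z^{z+\lambda}\varphi.
\]
By the Cauchy--Schwarz inequality and Lemma \ref{tangent}, the remaining $A$ contribute at most $1$ to $\E\sum_ie^{\lambda Ry_i}$, if $\lambda$ is small. Applying Lemma \ref{tangent} again, we find $f(\lambda)=\lambda^3/24$.

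Differentiating in $\lambda$, the minimizer satisfies $\varphi(z)=\varphi(z+\lambda)=\lambda^2/8$. So the two small solutions of $\varphi(\zeta)=x$ differ by $\sqrt{8x}$. Their sum is real analytic in $x$, and one of them is $\sw_t(x)$. Hence $\zeta(x):=\sw_t(-x+\ri0)$ has imaginary part $\sqrt{2x}$ for small $x>0$.

We extend this to all $x>0$, which is immediate if $\nu=0$. Otherwise,
\[
\frac{\Im\varphi(\zeta)}{\Im\zeta}=2\alpha_\infty\Re\zeta+\int\big(\beta^{-2}-|\beta+\zeta|^{-2}\big)\nu(d\beta)
\]
has positive derivative in $\Im\zeta$. So $\varphi'\ne0$ at the points of $\mathbb H$ where $\varphi$ is real. The solution $\zeta(x)$ of $\varphi(\zeta)=-x$ therefore continues analytically, as the boundary value of $\sw_t$ and with imaginary part $\sqrt{2x}$, as long as it stays bounded. Suppose it escapes at a finite $x$. Taking imaginary parts in
\[
-\frac x{\zeta^2}=\alpha_\infty+\int\frac{\nu(d\beta)}{\beta^2(\beta+\zeta)}
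\]
gives $\int\beta^{-2}|\beta+\zeta|^{-2}\nu(d\beta)=O(|\zeta|^{-3})$. Recall that $\int\beta^{-3}\nu(d\beta)<\infty$. Using Cauchy--Schwarz on $\beta\le2|\zeta|$, and $|\beta+\zeta|\ge\beta/2$ elsewhere, we see that the displayed integral tends to $0$. This contradicts $\alpha_\infty>0$. So $\mu_t$ has density $\sqrt{2|x|}/\pi$, and $\sw_t(z)=\sqrt{2z}$.

\emph{Step 6: Conclusion.} By Steps 4 and 5 and continuity in $t$, we have $\sw_0(z)=\sqrt{2z}$. At $t=0$ and $x=10^5$, the bound \eqref{outlier} shows that $A$ is typical with $\beta_1\ge101$, outside probability $e^{-R^3}$. For such $A$, Step 3 gives $\varphi_A\to\zeta^2/2$ uniformly on $|\zeta|\le50$.
\end{proof}

\section{Curvature Approximation}\label{s:curvature}

In this section we establish Proposition \ref{curvature} and show that the edge depends only weakly on $W$. We write $\rho=S\Lambda^{-C}$, where the exponent may be increased finitely many times.

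\subsection{Analyticity in Time}

Set $X(t,\zeta)=\cX_t(\omega_*+\tau(t)\zeta)$ and $\mathcal D=\{|\zeta|\le20R\}\cup\{|\arg\zeta|\le5\pi/6\}$.

\begin{lem}\label{analytic}
Let $W$ be regular. For complex $|t|\le\rho$, the function $X(t,\cdot)$ has a unique critical point $\zeta_c(t)$ in $\{|\zeta|\le R\}$. The functions
\[
\gamma_W(t)=X(t,\zeta_c(t)),\qquad\Psi(t,\zeta)=\int_0^\zeta\big(X(t,\zeta_c(t)+\xi)-\gamma_W(t)\big)d\xi
\]
are analytic for $|t|\le\rho$ and $\zeta\in\mathcal D$, with $|\gamma_W|\le R^2$ and $|\Psi|\le C|\zeta|^3$. Moreover, the following hold.
\begin{enumerate}
\item We have $\Re\Psi\le-c|\zeta|^2(|\zeta|\wedge R)$ if $\arg\zeta=\pm\pi/3$, and $\Re\Psi\ge c|\zeta|^2(|\zeta|\wedge R)$ if $\arg\zeta=\pm4\pi/5$.
\item We have $\Psi=\alpha_W(t)\zeta^3/3+\widetilde\alpha_W(t)\zeta^4+O(|\zeta|^5/R^2)$, where $|\alpha_W-1/2|\le1/100$ and $|\widetilde\alpha_W|\le C/R$.
\end{enumerate}
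\end{lem}

\begin{proof}
Suppose $|\zeta|\le50R$ or $|\arg\zeta|\le9\pi/10$. Then $\omega_*+\tau(0)\zeta$ is at distance at least $cS(R+|\zeta|)$ from the spectrum of $A(0)$. Passing to time $t$ changes the matrix $\omega_*+\tau\zeta-A$ by at most $C|t|(|\zeta|+\Lambda^2S)$ in norm. So $X$ is analytic for $|t|\le R\Lambda^{-3}$, with $|\partial_tX|\le\Lambda^C(R+|\zeta|)$ and $|\partial_\zeta X|\le\Lambda^CR$.

For $|t|\le\rho$ it follows that $|X-\zeta^2/2|\le R^2/50$ on $\{|\zeta|\le50R\}$. Rouch\'e's theorem gives the critical point, with $|\zeta_c|\le R/10$, and Cauchy's estimates give the bounds on $\gamma_W$, $\alpha_W$ and $\widetilde\alpha_W$. Since $|\zeta_c'|\le\Lambda^C$, and $\partial_\zeta\Psi$ vanishes to second order at $\zeta=0$, the Schwarz lemma gives
\[
|\Psi(t,\zeta)-\Psi(0,\zeta)|\le\Lambda^CR^{-1}|t|\,|\zeta|^2(|\zeta|\wedge R),\qquad\zeta\in\mathcal D.
\]
After decreasing $\rho$, it thus suffices to check the remaining bounds at $t=0$. There,
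\[
\Psi(0,\zeta)=\int_0^1\sum_i\frac{\theta^2\zeta^3\,d\theta}{r_i^2(r_i+\theta\zeta)},\qquad r_i\ge99R,\qquad\sum_ir_i^{-3}=\alpha_W(0),
\]
where the $-r_i$ are the poles. The argument of each term lies between $2\arg\zeta$ and $3\arg\zeta$, which gives part (1). The formula also gives $|\Psi|\le C|\zeta|^3$, and with it part (2) for $|\zeta|\ge R$.
\end{proof}

For $h\ge1$, let $\mathcal C_+$ consist of the rays $\arg w=\pm\pi/3$ outside the circle of radius $h$, joined by the arc through $h$. Define $\mathcal C_-$ likewise, with the angles $\pm4\pi/5$ and the arc through $-h$. Orient both upward, and write
\[
\mathcal I[F]=\frac1{(2\pi\ri)^2}\int_{\mathcal C_+}\int_{\mathcal C_-}\frac{F(w,z)}{w-z}\,dz\,dw,\qquad\mathsf A_\alpha(x,y)=\mathcal I\big[e^{\alpha(w^3-z^3)/3-wx+zy}\big].
\]
Thus $\mathsf A_\alpha$ is the Airy kernel on the scale $\alpha^{1/3}$.

Let $t\in[-\rho,\rho]$ and let $W$ be regular. By \cite{BH,Jo}, conditional on $W$, the points $\sy_i(t)-\gamma_W(t)$ are determinantal with kernel $\mathcal I[e^{\Psi(t,w)-\Psi(t,z)-wx+zy}]$. By Lemma \ref{analytic} with $h=1$, for $x,y\ge-1$ this kernel equals
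\begin{equation}\label{onetime}
\mathsf A_{\alpha_W(t)}(x,y)+\widetilde\alpha_W(t)\,\mathcal I\big[(w^4-z^4)e^{\alpha_W(t)(w^3-z^3)/3-wx+zy}\big]+O\big(R^{-2}e^{-(x+y)/2}\big).
\end{equation}
The middle term is antisymmetric in $(x,y)$. To see this, deform $\mathcal C_-$ to $-\mathcal C_+$ and substitute $(w,z)\mapsto(-z,-w)$. Inserting \eqref{onetime} into the Fredholm series for the largest point gives
\begin{equation}\label{near}
\PP\big[0\le\sy_1(t)-\gamma_W(t)\le C\,\big|\,W\big]\ge c.
\end{equation}
Let $\gamma(t)$ and $\alpha(t)$ be the means of $\gamma_W(t)$ and $\alpha_W(t)$ over regular $W$. They are analytic for $|t|\le\rho$.

\begin{proof}[Proof of Proposition \ref{curvature}]
Given $W$, the variable $\sy_1(t)$ has variance at most $CS$. So \eqref{near} and Proposition \ref{regular} give $|\fm-\gamma|\le CS^{1/2}$ on $[-\rho,\rho]$. Apply Lemma \ref{poly} to $\gamma(t)+t^2/2$, with $I=[-\rho/30,\rho/30]$ and $k=\lfloor\Lambda\rfloor$. By Cauchy's estimates, $|\gamma''(0)+1|\le\Lambda^C(\varepsilon+S^{-3/2}+e^{-\Lambda})$. Also $|\gamma'''|\le\Lambda^C/S$ for $|t|\le\rho/2$. So we may take $P$ to be the second Taylor polynomial of $\gamma$ at $0$.
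\end{proof}

\subsection{Concentration of the Edge}

From now on we assume that $\Lambda\ge(\log S)^2$. For regular $W$, set
\[
s_W=\sup_{|t|\le\rho}\big(|\gamma_W(t)-\gamma(t)|+S^2|\alpha_W(t)-\alpha(t)|\big).
\]

\begin{lem}\label{edgeconc}
After decreasing $\rho$, we have $\PP[s_W>\theta\Lambda^C/S\mid W\text{ is regular}]\le2e^{-\theta^2}$ for all $\theta>0$.
\end{lem}

\begin{proof}
Let $W$ and $W'$ be independent and regular, and use primes for objects built from $W'$ in this proof. Let $\Delta$ be the supremum of $|g_t(z)-g_t'(z)|$ over real $|t|\le\rho$ and over $|z|\le S^2$ with $\Im z\ge S^2\Lambda^{-20}$. The functional $\sum_i(z-\sy_i(t))^{-1}$ has Lipschitz constant $\Lambda^CS^{-2}$. So Lemma \ref{free}, \eqref{conc}, and a union bound over a net of polynomial size show that $\Delta$ has Gaussian tails on the scale $\Lambda^CS^{-2}$.

Fix a real $t$, and let $I=\zeta_c(t)+e^{\ri\pi/4}[R/4\Lambda^2,R]$. For $\zeta\in I$, the point $z=X(t,\zeta)$ has $\Im z\ge cR^2\Lambda^{-4}$. Its preimages under $\cX_t$ and $\cX_t'$ differ by at most $\tau(t)\Delta$, and the derivative of $\cX_t'$ between them is at most $\Lambda^C$. Hence $|X-X'|\le\Lambda^CS\Delta$ on $I$.

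Lemma \ref{poly} with $k=\lfloor\Lambda\rfloor$ now gives $|X-X'|\le\Delta_1:=\Lambda^C(S\Delta+S^{-1})$ on the disc of radius $R/2\Lambda^2$ about $\zeta_c(t)$. Both functions have second derivative close to $1$. Therefore
\[
|\gamma_W(t)-\gamma_{W'}(t)|+S^2|\alpha_W(t)-\alpha_{W'}(t)|\le\Lambda^C\Delta_1.
\]
Indeed, this follows from Cauchy's estimates if $\Delta_1\le cR^2\Lambda^{-4}$, and it is trivial otherwise. Applying Lemma \ref{poly} in $t$ extends the bound to a complex disc. Averaging over $W'$ proves the lemma.
\end{proof}

By \eqref{near} and Lemma \ref{edgeconc}, $\sy_1(t)$ lies within $C$ of $\gamma(t)$ with probability at least $c$. Its law is log-concave, so it has bounded variance and exponential tails. In particular,
\begin{equation}\label{tails}
|\fm(t)-\gamma(t)|\le C,\qquad\PP\big[|\sy_1(t)-\gamma(t)|>\theta\big]\le Ce^{-c\theta},\qquad t\in[-\rho,\rho].
\end{equation}
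We repeat the proof of Proposition \ref{curvature} with this improved bound. After decreasing $\rho$, we get for complex $|t|\le\rho$ that
\begin{equation}\label{gamma}
S^{-2}|\gamma(t)+t^2/2|+S^{-1}|\gamma'(t)+t|+|\gamma''(t)+1|\le\eta:=\Lambda^C\varepsilon.
\end{equation}

\section{Airy Statistics}\label{s:airy}

In this section we establish Proposition \ref{airy}. We allow the exponent in $\eta=\Lambda^C\varepsilon$ to increase. We may assume that $\eta$ is small and that $S$ is large in terms of $D$, since otherwise there is nothing to prove.

\subsection{A Formula for the Kernel}

Let $p_t$ be the heat kernel, and let $\Gamma_{ki}=p_{b-a}(u_i,v_k)$. By the Karlin--McGregor formula, $\sy(0)$ is determinantal with the entire kernel
\begin{equation}\label{kernel}
K(x,y)=\sum_{i,k}p_{-a}(u_i,x)(\Gamma^{-1})_{ik}\,p_b(y,v_k).
\end{equation}
Below we write $r=y-x$ and $\varrho=|x|+|y|$.

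\begin{lem}\label{laplace}
For all $x,y\in\mathbb C$, we have $K(x,y)=\E K_W(x,y)$, where
\[
K_W(x,y)=\frac1{2\pi\ri}\int_{\Re\lambda=1}e^{-\lambda(x+y)/2}M_W(r/\lambda,\lambda)\,d\lambda.
\]
Moreover, $|K_W(x,y)|\le\exp(\Lambda^C(S^2+S\varrho+\varrho^2/S))$ for every $W$.
\end{lem}

\begin{proof}
With $t=r/\lambda$, a Gaussian integral gives
\[
\int_{\mathbb R}e^{\lambda\xi}K\Big(\xi-\frac r2,\xi+\frac r2\Big)d\xi=\sum_{i,k}\Gamma_{ki}(\Gamma^{-1})_{ik}\exp\Big(\lambda\frac{(b-t)u_i+(t-a)v_k}{b-a}+\frac{\lambda^2\tau(t)}2\Big).
\]
For real $t\in(a,b)$, the same computation on the diagonal of the kernel at time $t$ shows that the right side is $\E\sum_ie^{\lambda\sy_i(t)}=\E M_W(t,\lambda)$. Both expressions are entire in $t$, so they agree for all $t$. Laplace inversion gives the formula, once we have the following bounds.

Let $\Re\lambda=1$. Then $M_W(r/\lambda,\lambda)=\E\Tr e^{Z+\sigma G}$, with $Z=\lambda A(0)+rA'$ and $\sigma^2=(r-a\lambda)(b\lambda-r)/(b-a)$. We have $|\Re\sigma|\le C(S^{1/2}+|r|S^{-1/2})$. The norm of a matrix exponential is at most that of the exponential of the Hermitian part, so
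\[
|M_W|\le\exp\big(\Lambda^C(S^2+S|r|+|r|^2/S)\big).
\]
If $|\lambda|\ge\Lambda^C(S+|r|/S)$, then $\Re\sigma^2\le-cS|\lambda|^2$. In that range, \eqref{bh} on the circle of radius $\|Z\|+|\sigma|n^{1/2}$ gives $|M_W|\le e^{-cS|\lambda|^2}$. Integrating these two estimates proves the bound on $K_W$.
\end{proof}

\subsection{Kernel Asymptotics}

Set $H=(\log S)^2$. For $x\in\mathbb C$, let $x_+$ be the nearest point of $[0,H]$, and let $\langle x\rangle=|x-x_+|$. Define the weight
\[
\cW(x)=\exp\big(-x_+/4+\langle x\rangle^2/1000D\big).
\]
Let $\ell$ be the tangent line to $\gamma$ at $0$. By \eqref{gamma}, $|\ell(0)|\le S^2$ and $|\ell'|\le S$.

\begin{prop}\label{asymptotic}
The kernel \eqref{kernel} of $\sy-\ell$ satisfies $|K(x,y)-\mathsf A_{1/2}(x,y)|\le C_D\eta\,\cW(x)\cW(y)$ for all $x,y\in\mathbb C$.
\end{prop}

\begin{proof}
Subtracting $\ell$ changes $A(t)$, $\gamma_W(t)$ and $\gamma(t)$ by $-\ell(t)$, and leaves $\Psi$ unchanged. So we may assume that $\gamma(0)=\gamma'(0)=0$. Abbreviate $\alpha=\alpha(0)$ and $\lambda=w-z$, and set
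\[
K_{q,\alpha}(x,y)=\mathcal I\Big[\exp\Big(\frac{\alpha(w^3-z^3)}3-\frac{qr^2}{2\lambda}-\frac{\lambda(x+y)}2\Big)\Big].
\]
Moving both contours to vertical lines and integrating over $w+z$ shows that $\mathsf A_\alpha=K_{1/(2\alpha),\alpha}$. We first prove that
\begin{equation}\label{first}
K(x,y)=K_{1,\alpha}(x,y)+\alpha'(0)J(x,y)+O_D\big(\eta\,\cW(x)\cW(y)\big),
\end{equation}
where $J$ is antisymmetric and bounded by $C_D\cW(x)\cW(y)$. We then determine $\alpha$ and $\alpha'(0)$.

\emph{Step 1: Contours.} Call $W$ good if it is regular and $s:=s_W\le S^{1/2}$. The other $W$ have probability at most $\exp(-S^{2.9})$, so by Lemma \ref{laplace} they contribute only to the error in \eqref{first}. If $\langle x\rangle+\langle y\rangle>S^{5/4}$, then $K$ is itself within that error by the same lemma. So are $K_{1,\alpha}$ and $J$, by the bound on $E_0$ below, which holds for all $x,y$ with $R=\infty$.

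Hence let $W$ be good and $\langle x\rangle+\langle y\rangle\le S^{5/4}$, and take
\[
h=1+\big(\langle x\rangle+\langle y\rangle+s\big)^{1/2}.
\]
Whenever $|\lambda|\ge ch$, the time $t=r/\lambda$ satisfies $|t|\le C(H+h)\le S^{2/3}$, so Lemma \ref{analytic} applies.

Move the line of integration in Lemma \ref{laplace} far to the right, and insert \eqref{mw} with $\omega_0$ at the critical point for time $t$. The poles in $z$ lie outside $\mathcal D$, so we may take for its contour a long piece of $\mathcal C_-$, closed on the left. Deform $w=z+\lambda$ to $\mathcal C_+$, and then open the $z$ contour to $\mathcal C_-$. Both moves are justified by the Gaussian factor $e^{\tau(t)(w^2-z^2)/2}$ in the integrand. We obtain $K_W=\mathcal I[e^E]$, where
\[
E=\lambda\gamma_W(t)+\Psi(t,w)-\Psi(t,z)-\lambda(x+y)/2,\qquad t=r/\lambda.
\]

\emph{Step 2: Expansion.} Let $E_0$ be the exponent in $K_{1,\alpha}$, and set
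\[
E_1=\lambda\gamma_W(0)+\alpha'(0)\frac{r(w^3-z^3)}{3\lambda}+\widetilde\alpha_W(0)(w^4-z^4),\qquad\Upsilon=1+|w|+|z|+\varrho.
\]
By \eqref{gamma},
\[
\lambda\gamma_W(t)=\lambda\gamma_W(0)-(1+O(\eta))\frac{r^2}{2\lambda}+O\Big(\frac{s|r|}\rho\Big).
\]
Together with Lemma \ref{analytic} and Cauchy's estimates in $t$, this gives
\[
|E_1|\le\Lambda^C(s+S^{-1})\Upsilon^4,\qquad|E-E_0-E_1|\le C(\eta+\Lambda^Cs/S)\Upsilon^5.
\]
On the contours, $\Re\lambda\ge1$ and $|\arg\lambda|\le\pi/3$. Also $r$ is within $h^2$ of a real number, so the term involving $r^2/\lambda$ has real part at most $Ch^3$. Since $h\le R$, part (1) of Lemma \ref{analytic} gives
\[
\max\{\Re E,\Re E_0\}\le Ch^3-\frac{x_++y_+}3-c|w|^2(|w|\wedge R)-c|z|^2(|z|\wedge R).
\]
Expanding the exponential to first order, we find
\[
\big|K_W-\mathcal I[e^{E_0}(1+E_1)]\big|\le C_D(\eta+\Lambda^Cs^2)e^{Cs^{3/2}}\cW(x)\cW(y).
\]
By Lemma \ref{edgeconc}, the right side has mean $O_D(\eta\,\cW(x)\cW(y))$.

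The integrals on the left do not depend on $h$, so we may average them over good $W$. The first term of $E_1$ has negligible mean, because $\gamma(0)=0$. The third integrates to zero, by the substitution $(w,z)\mapsto(-z,-w)$. The second is odd in $r$ and defines $J$. This proves \eqref{first}.

\emph{Step 3: The value of $\alpha$.} We compute the two-point function of $\sy(0)$ in $L^1([0,1]^2)$ in two ways. First, it equals $K(x,x)K(y,y)-K(x,y)K(y,x)$. Since $J$ is antisymmetric and $|\alpha'(0)|\le\Lambda^C/S$, by \eqref{first} this is
\[
\mathsf A_\alpha(x,x)\mathsf A_\alpha(y,y)-K_{1,\alpha}(x,y)^2+O(\eta).
\]
Second, it is the average of the conditional two-point functions given $W$. These have mass at most $n^2$, so we may discard those $W$ that are not regular or have $s_W>1$. For the others we use \eqref{onetime}, whose antisymmetric term again cancels to first order. Expanding in $\gamma_W(0)$, which is centered with variance $O(\eta)$, gives
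\[
\mathsf A_\alpha(x,x)\mathsf A_\alpha(y,y)-K_{1/(2\alpha),\alpha}(x,y)^2+O(\eta).
\]
Near the diagonal we have $K_{q,\alpha}\ge c$, and
\[
\partial_qK_{q,\alpha}(x,y)=-\frac{r^2}2\int_0^\infty K_{q,\alpha}(x+\xi,y+\xi)\,d\xi\le-cr^2.
\]
So the two computations force $\alpha=1/2+O(\eta)$.

The same argument applies with the origin of time moved to any real $|t_0|\le\rho/2$, and it gives $\alpha(t_0)=1/2+O(\eta)$. Lemma \ref{poly} then yields $|\alpha'(0)|\le\eta$. Inserting both estimates into \eqref{first} proves the proposition.
\end{proof}

\subsection{Proof of Proposition \ref{airy}}

We pass from kernels to laws by an expansion over paths, in the spirit of \cite{BCR}. The \emph{picture} of a family of paths records, at each time in $[-D,D]$, the multiset of their values that lie in $(-D,H)$.

\begin{lem}\label{picture}
Suppose two free ensembles, on intervals containing $[-2D,2D]$, have kernels within $\eta\,\cW(x)\cW(y)$ of $\mathsf A_{1/2}$ on $\mathbb C^2$, where $\eta\le1$. Then the laws of their pictures are within $C_D\eta$ in total variation. The constant does not depend on $H$.
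\end{lem}

\begin{proof}
Let $\mathbf W$ be Wiener measure on paths over $[-D,D]$, with starting point distributed according to Lebesgue measure. Consider the signed measure
\[
\frac{\det[p_{-D-a}(u_i,f_k(-D))]\,\det[p_{b-D}(f_k(D),v_i)]}{n!\det\Gamma}\prod_k\mathbf W(df_k).
\]
Exchanging two paths after their first meeting reverses the sign and preserves the picture. So intersecting families cancel, and the picture has the same law under this measure as under the ensemble.

By the Andr\'eief identity, the correlation functions of the signed measure are $\det[\widetilde K(f_i(-D),f_k(D))]$. Here $\widetilde K$ is \eqref{kernel} with both times shortened by $D$. Equivalently,
\[
\widetilde K(x,y)=\E K\big(x+\ri D^{1/2}\mathcal N,\,y+\ri D^{1/2}\mathcal N'\big),
\]
for independent standard Gaussians $\mathcal N,\mathcal N'$. Hence on $\mathbb R^2$ the two kernels $\widetilde K$ are bounded by $C_D\cW(x)\cW(y)$, and they differ by at most $C_D\eta\,\cW(x)\cW(y)$.

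The picture depends only on the paths in the set $\Omega$ of those that enter $(-D,H)$. By inclusion--exclusion, any functional of it with values in $[0,1]$ has expectation
\[
\sum_{k\ge0}\frac1{k!}\int_{\Omega^k}F_k(f_1,\ldots,f_k)\det\big[\widetilde K(f_i(-D),f_j(D))\big]_{i,j\le k}\,d\mathbf W^k,
\]
where $|F_k|\le2^k$ and $F_k$ does not depend on the ensemble. The Gaussian tail for the range of a path gives $\int_\Omega\cW(f(-D))\cW(f(D))\,d\mathbf W\le C_D$. By Hadamard's inequality, the two series differ by at most $\eta\sum_kC_D^kk^{k/2+1}/k!$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{airy}]
For $q$ near $1$, consider the watermelon with $q^2L^3/2$ curves on $[-L,L]$, starting and ending at $-qL^2$. As $L\to\infty$, it converges to $\cS^{[q]}$ by \cite[Theorem 3.1]{CH}. Its matrix $A(t)$ is a deterministic scalar, and the bounds of Lemma \ref{analytic} hold with $R$ and $\rho$ of order $L$. Explicitly,
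\[
\gamma(t)=qL(L^2-t^2)^{1/2}-qL^2,\qquad\alpha(0)=1/2q.
\]
Add a small affine function $\ell_0$. For fixed $H$, Steps 1 and 2 in the proof of Proposition \ref{asymptotic} show that the resulting kernel differs from $\mathsf A_{1/2}$ by at most
\[
C_D\big(|q-1|+|\ell_0(0)|+|\ell_0'|+o(1)\big)\cW(x)\cW(y).
\]

The picture of an ensemble determines its image under $\pi_D$, provided the top curve stays below $H$ on $[-D,D]$. By \eqref{tails} and \eqref{conc}, this fails with probability at most $C_De^{-cH}$, both for $\sy-\ell$ and for the watermelons. Total variation is lower semicontinuous under weak convergence. So comparing $\sy-\ell$ with the watermelon at $(q,\ell_0)=(1,0)$, through Proposition \ref{asymptotic} and Lemma \ref{picture}, gives $\TV_D(\sy-\ell,\cS)\le C_D\eta$. Comparing two watermelons, and then letting $H\to\infty$, gives \eqref{lip}.
\end{proof}

\section{Optimality of the Rate}\label{s:optimal}

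In this section we establish Theorem \ref{optimal}. In both examples the curvature at the origin exceeds one, so the top curve fluctuates less than $\cS_1$ does. No random shift can make up for this.

\begin{proof}[Proof of Theorem \ref{optimal}]
Let $\chi(r)$ be the largest probability that $\cS_1(0)$ lies in an interval of length $r$. Since $\cS_1(0)$ has a positive continuous density, $\chi(r)\ge\chi(1)+c(r-1)$ for $r\in[1,2]$. Fix $D$ with $\PP[\cS_1(0)\le1-D]\le\chi(1)$.

Let $I$ be an interval of length one. Either $I-\ell(0)$ lies in $(-D,\infty)$, or it lies in $(-\infty,1-D]$. In both cases
\[
\PP[\cL_1(0)\in I\mid\cG]\le\chi(1)+2d_D\big(\mathrm{Law}(\cL-\ell\mid\cG),\cS\big).
\]
So if $\cL_1(0)$ has the law of $q^{-1/3}\cS_1(0)$ plus a constant, with $q\in[1,2]$, then the left side of \eqref{bound} is at least $c(q-1)$. The same holds asymptotically if it converges to such a law. The first part of the theorem follows by taking $\cL=\cS^{[1+\delta]}$.

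For the second part, let $m$ be large and $\theta=e^{-4m}$. Consider the Fej\'er kernel $\phi(x)=\int_0^m(1-k/m)\cos(kx)\,dk$. It is nonnegative with integral $\pi$, and $\phi(0)=m/2$ and $\phi''(0)=-m^3/12$. Let $\mu$ be the measure on $(-\infty,0)$ with the positive density
\[
\frac{\sqrt{2|x|}}\pi\bigg(1-\theta\int_0^m\Big(1-\frac km\Big)\cosh(\pi k)\cos(k\log|x|)\,dk\bigg).
\]
Using $\int_0^\infty x^{p-1}(\omega+x)^{-1}dx=\pi\omega^{p-1}/\sin(\pi p)$ at $p=1/2+\ri k$, we find for $\omega>0$ that
\[
\mathsf g(\omega):=\int\Big(\frac1{\omega-x}-\frac1{|x|}\Big)\mu(dx)=-\sqrt{2\omega}\,\big(1-\theta\phi(\log\omega)\big).
\]
Set $\gamma(s)=\min_{\omega>0}(\omega+s\,\mathsf g(\omega))$ and $s_0=-1/\mathsf g'(1)=\sqrt2/(1-\theta m/2)$. For $|s-s_0|\le1$ we have $\gamma(s)+s^2/2=\theta s^2\phi(\log(s^2/2))+O(\theta^2m^C)$. Therefore
\begin{equation}\label{example}
\int_{s_0-1}^{s_0+1}\big|\gamma(s)+s^2/2\big|\,ds<C\theta,\qquad q:=\frac1{s_0^3\,\mathsf g''(1)}=\frac{(1-\theta m/2)^3}{1-\theta m/2-\theta m^3/3}>1+\frac{\theta m^3}4.
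\end{equation}
Restrict $\mu$ to $[-L,0]$, and redefine $\mathsf g$, $\gamma$, $s_0$ and $q$ accordingly. For large $L$, the two inequalities in \eqref{example} persist, and $\mu$ has mass greater than $2$.

Run Dyson Brownian motion with $\lfloor\mu(\mathbb R)T^3\rfloor$ particles, started from $T^2$ times the quantiles of $\mu$. Given its positions at two positive times, it is a free ensemble between them. The integral $\int(x-y)^{-2}\mu(dx)$ is infinite for each $y$ in the support, so \cite[Theorem 1.1]{CP} applies and gives two statements. First, the top particle at time $sT$, divided by $T^2$, converges in probability to $\gamma(s)$ plus a linear function of $s$. Second, at time $s_0T$ and after deterministic centering, it converges in law to $(s_0^3\mathsf g''(1)/2)^{1/3}$ times a GUE Tracy--Widom variable. That limit is the law of $q^{-1/3}\cS_1(0)$.

Center time at $s_0T$ and subtract a deterministic affine function. By \eqref{example}, for large $T$ the resulting ensemble satisfies Assumption \ref{a:main} with $\delta=C\theta$. The left side of \eqref{bound} is then at least $c\theta m^3\ge c\delta|\log\delta|^3$. Every small $\delta$ arises from some $m$, so this completes the proof.
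\end{proof}

\end{document}
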